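# Framed Seiberg–Witten circles and diffeomorphisms of homotopy K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct exotic diffeomorphisms of 4-manifolds homeomorphic to the K3 surface. We also show that the boundary Dehn twist of a simply connected 4-manifold can survive in the abelianized mapping class group, which answers a question of Lindblad.

## Table of Contents

1. Introduction
2. Preliminaries
3. The framed moduli space
4. Free involutions
5. Exotic diffeomorphisms
6. The boundary Dehn twist

Appendix A. Two lemmas on framings

## 1. Introduction

A diffeomorphism is *exotic* if it is isotopic to the identity through homeomorphisms but not through diffeomorphisms. For a closed simply connected 4-manifold $X$, the exotic classes are the nontrivial elements of the Torelli group
$$\mathcal T(X)=\ker\big(\pi_0\mathrm{Diff}^+(X)\to \mathrm{Aut}\,H^2(X;\mathbb Z)\big),$$
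see [21], [9]. Ruberman [23] found the first examples, on connected sums with $b^+$ even. Kronheimer and Mrowka [14] found one on $K3\#K3$, and Baraglia [1] has treated connected sums with $b^+$ odd. The first irreducible examples, certain elliptic surfaces and complete intersections, are due to Baraglia and Konno [3]; see also Konno [12]. To our knowledge, no exotic diffeomorphism was known on any manifold homeomorphic to K3.

A related question concerns the Dehn twist along the boundary of a punctured 4-manifold. For K3 it is nontrivial [2], [14], but Y. Lin [15] showed that it dies in the abelianized mapping class group. Lindblad [16] wrote it as a commutator for complete intersections and their connected sums. He asked whether its abelianization is nontrivial for *any* closed simply connected 4-manifold.

In this paper we produce exotic diffeomorphisms of homotopy K3 surfaces and answer Lindblad's question affirmatively. The difficulty common to both problems is that, for $b^+$ odd, the Seiberg–Witten moduli space over a mapping torus has odd dimension, so there are no points to count.

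**Framed circles**

Our set-up resembles the Bott-type theory of Wang and Ye [30]. They divide only by based gauge transformations, so that each irreducible solution becomes a circle. They remove the reducibles by adding to the Dirac equation a spinor which breaks the remaining $S^1$ symmetry.

In dimension four this gives a framed manifold, which represents the nonequivariant Bauer–Furuta class. Over a mapping torus the circles sweep out a framed surface, and we use its Arf invariant. Invariants of this kind already appear in [14] and [1]. They depend in general on a trivialization of an index bundle, and we control this dependence in two different ways.

**Pairs of free involutions**

The first way is to use a spin$^c$ structure whose Seiberg–Witten invariant is even. The trivialization is then irrelevant. For a free involution we sort the circles by their isotropy and express the Arf invariant through the Seiberg–Witten invariants of the quotient *modulo 4*. This refines the mod 2 comparison between a double cover and its base (cf. [22], [19]).

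We then construct one manifold with several free involutions which act identically on homology, but whose quotients differ modulo 4. Their products are exotic. The outcome is Main Theorem I: *for every $r$ there is a homotopy K3 surface whose Torelli group surjects onto $(\mathbb Z/2)^r$.* The same holds for a large class of fibre sums, including irreducible non-spin ones. One of the homotopy K3 examples is symplectic.

**A rigid positive subspace**

The second way is to make the trivialization canonical. For a spin family the only obstacle is the bundle $H^+$, and this bundle is responsible for Lin's theorem. We arrange that all diffeomorphisms fix a maximal isotropic subspace of $H^2$, which trivializes $H^+$ in every family. The outcome is Main Theorem II: *for infinitely many symplectic homotopy K3 surfaces, the boundary Dehn twist generates a direct factor $\mathbb Z/2$ of the mapping class group.*

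Some further credits are due. Changing a free action by surgery on its quotient goes back to Ue [28]. Chen and Kwasik [6] used knot surgeries on several tori to restrict the symmetries of a homotopy K3 surface. A configuration of four tori with one linear relation appears in McMullen–Taubes [17].

We do not decide whether the standard K3 surface has an exotic diffeomorphism.

## 2. Preliminaries

Closed 4-manifolds are smooth, connected and oriented, with $b_1=0$. We identify surfaces with their Poincaré duals. For a spin$^c$ structure $\mathfrak s$ on $X$ put
$$k=\tfrac18\big(c_1(\mathfrak s)^2-\mathrm{sign}\,X\big),\qquad d(\mathfrak s)=2k-1-b^+(X).$$
When $d(\mathfrak s)=0$ we have the invariant $SW(X,\mathfrak s)\in\mathbb Z$. Its sign depends on an orientation of $H^+$, and for $b^+=1$ it depends on a chamber. An even integer and its negative agree modulo 4, so overall signs will not affect our formulas.

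Since $b_1=0$, the Coulomb condition gives a global slice for the based gauge group (compare [30, Lemma 3.7]). The Seiberg–Witten map on this slice has the following finite dimensional approximation.

**Proposition 2.1** ([4], [5], [24], [2]). *A smooth bundle with fibre $X$ over a compact manifold $B$, with a fibrewise spin$^c$ structure, determines a fibrewise based $S^1$-map of one-point compactifications*
$$f:(V\oplus U)^+\to W^+,\qquad W=V'\oplus U\oplus H^+,$$
*with the following properties.*

1. *$V,V'$ are complex bundles on which $S^1$ acts by scalars, and $V-V'$ is the Dirac index, of rank $k$. The bundles $U,H^+$ are real with trivial action, and $f|_U$ is the inclusion.*
2. *$f$ is unique up to suspension and equivariant homotopy, and is compatible with restriction of the base.*
3. *Let $B$ be a point, $d(\mathfrak s)=0$ and $0\ne h\in H^+$. After a small equivariant perturbation, $f^{-1}(h)$ is a finite union of transversal free orbits, whose signed count is $SW(X,\mathfrak s)$. If $b^+=1$, the sign of $h$ selects the chamber.*
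4. *If a finite group acts on all the data, $f$ can be taken equivariant. For a spin family, $V,V'$ and the suspensions in (2) can be taken quaternionic.*

Next we recall Pontryagin's description of $\pi_1^s$ and $\pi_2^s$. All framings are stable framings of tangent bundles. The translation invariant framing of a circle does not bound, and twisting it by the generator of $\pi_1(O)$ gives the bounding one.

On a closed framed surface, put $q(c)=1$ if the embedded circle $c$ inherits the nonbounding framing, and $q(c)=0$ otherwise. This defines a quadratic refinement of the mod 2 intersection form. Its Arf invariant gives the isomorphism $\pi_2^s\cong\mathbb Z/2$. For a torus with homology basis $a,b$ it equals $q(a)q(b)$.

**Definition 2.2.** Let $e:T^2\times D^2\to N$ be an embedding, with coordinates $(x,y)$ on $T^2=(\mathbb R/\mathbb Z)^2$. Let $M_J$ be the exterior of a knot $J$. Identify $\partial M_J$ with $\mathbb R/\mathbb Z\times\partial D^2$ so that the $y$-circle is the meridian and $\partial D^2$ is the longitude. The *knot surgery* $N_J$ is obtained by replacing the image of $e$ with $\mathbb R/\mathbb Z\times M_J$.

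The boundary identification extends to a homology equivalence $M_J\to\mathbb R/\mathbb Z\times D^2$. It gives a degree one *collapse map* $N_J\to N$. We use this map to identify the cohomology rings and the spin$^c$ structures of the two manifolds.

**Lemma 2.3.** *Let $N$ be simply connected, possibly with boundary. Perform knot surgeries in disjoint tubes whose boundary $y$-circles are null-homotopic in the complement of the tubes. Then the result is simply connected.*

*Proof.* Each knot group dies, being normally generated by its meridian. Hence the longitudes die. These are the meridians of the tubes, and they normally generate the fundamental group of the complement. Apply van Kampen's theorem. ∎

**Proposition 2.4** (Knot surgery formula). *Let $b^+(N)\ge1$, and suppose that the core torus $T$ of $e$ is not a torsion class. Write the symmetrized Alexander polynomial as $\Delta_J(t)=\sum a_it^i$. Then, up to an overall sign,*
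$$SW(N_J,\mathfrak s)=\sum_i a_i\,SW(N,\mathfrak s-iT).$$
*If $b^+=1$, this holds in each chamber.*

This is the theorem of Fintushel and Stern [7], stated there for c-embedded tori in simply connected manifolds. In the above generality it comes from Taubes' product formula along $T^3$, in its form for individual spin$^c$ structures [27, §2]. Indeed, $N$ and $N_J$ share the complement of the tube, and by [18] the relative invariant of $\mathbb R/\mathbb Z\times M_J$ is $\Delta_J$ times that of $T^2\times D^2$.

**Proposition 2.5** (Taubes [25]). *Let $(N,\omega)$ be symplectic with canonical spin$^c$ structure $\mathfrak s_0$. Then $SW(N,\mathfrak s_0)=\pm1$, and $SW(N,\mathfrak s_0+a)=0$ whenever $a\ne0$ and $\omega\cdot a\le0$. If $b^+=1$, this refers to the symplectic chamber.*

## 3. The framed moduli space

**Assumption 3.1.** In this section $X$ is simply connected, $b^+(X)\equiv3 \pmod 4$ and $d(\mathfrak s)=0$. Thus $k$ is even.

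**Definition 3.2.** A *framing* of a family over $B$ is a stable trivialization of the real virtual bundle $TB+V-V'-H^+$. Choose a section $w$ of $W$, perturb $f$ to be smooth near $f^{-1}(w)$ and transversal to $w$, and put
$$\mathcal M=f^{-1}(w).$$

This is a compact manifold of dimension $\dim B+1$. It is framed, since $T\mathcal M\oplus W\cong TB\oplus V\oplus U$. The $V'$ component of $w$ is analogous to the spinor perturbation of [30]. The framed cobordism class of $\mathcal M$ does not depend on $w$ or on the perturbation, so we may compute it with any transversal choice.

**Lemma 3.3.** *In the situation of Proposition 2.1(3), every orbit in $f^{-1}(h)$ is nonbounding. Hence the class of $\mathcal M$ in $\pi_1^s$ is $SW(X,\mathfrak s)$ modulo 2.*

*Proof.* For $x\in f^{-1}(h)$ let $ix$ be the tangent vector to its orbit. By transversality,
$$A_x:V\oplus U\to W\oplus\mathbb R,\qquad A_x(v)=\big(df_x(v),\langle v,ix\rangle\big)\tag{3.1}$$
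is an isomorphism. The framing of the orbit differs from the translation invariant one by the loop $A_{e^{i\theta}x}=e^{i\theta}A_xe^{-i\theta}$. The class of this loop in $\pi_1(O)$ is $\dim_{\mathbb C}V'-\dim_{\mathbb C}V\equiv k\equiv0$. ∎

Let $\mathcal D(X,\mathfrak s)$ be the subgroup of $\pi_0\mathrm{Diff}^+(X)$ which preserves $\mathfrak s$ and the orientation of $H^+$. It contains $\mathcal T(X)$.

For $g\in\mathcal D(X,\mathfrak s)$, the structure $\mathfrak s$ extends over the mapping torus $X_g\to S^1$. The extension is unique up to isomorphism, because $H^2(X_g)\to H^2(X)$ is injective. The family has a framing, because $H^+$ is orientable. We obtain a closed framed surface $\mathcal M_g$.

**Proposition 3.4.** *If $SW(X,\mathfrak s)$ is even, then $\beta_{\mathfrak s}(g)=\mathrm{Arf}(\mathcal M_g)$ is independent of the framing, and*
$$\beta_{\mathfrak s}:\mathcal D(X,\mathfrak s)\to\mathbb Z/2$$
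*is a homomorphism.*

*Proof.* Two framings differ by a map $S^1\to O$. A constant map does not change the Arf invariant. By Lemmas A.1 and 3.3, the generator of $\pi_1(O)$ changes it by $SW(X,\mathfrak s)\equiv0$. Isotopic diffeomorphisms have isomorphic mapping tori, so $\beta_{\mathfrak s}$ is well defined.

Given $g,g'$, take a bundle over a pair of pants with boundary $X_g$, $X_{g'}$ and $X_{gg'}$. The base is homotopy equivalent to a wedge of two circles, so $\mathfrak s$ extends and a framing exists. The resulting 3-manifold $\mathcal M$ is a framed cobordism from $\mathcal M_g\sqcup\mathcal M_{g'}$ to $\mathcal M_{gg'}$. ∎

## 4. Free involutions

Let $\sigma$ be a free orientation preserving involution of a simply connected $X$, with quotient $\pi:X\to N$. Let $\kappa\in H^2(N;\mathbb Z)$ be the class of the flat line bundle defined by the cover. The kernel of $\pi^*$ on $H^2(N;\mathbb Z)$ is $\{0,\kappa\}$.

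Let $\bar{\mathfrak s}$ be a spin$^c$ structure on $N$ with $d(\bar{\mathfrak s})=0$, and put $\mathfrak s=\pi^*\bar{\mathfrak s}$. Then $b^+(N)$ is odd, $b^+(X)=2b^+(N)+1$ and $d(\mathfrak s)=0$. So Assumption 3.1 holds. The $(-1)$-eigenspace of $\sigma$ in $H^+$ has the even dimension $b^+(N)+1$, so $\sigma\in\mathcal D(X,\mathfrak s)$. Write
$$w_+=SW(N,\bar{\mathfrak s}),\qquad w_-=SW(N,\bar{\mathfrak s}+\kappa),$$
using one chamber for both if $b^+(N)=1$.

**Proposition 4.1.** *We have $SW(X,\mathfrak s)\equiv w_++w_-\pmod 2$. If $w_+$ and $w_-$ are even, then*
$$\beta_{\mathfrak s}(\sigma)\equiv\tfrac12\big(SW(X,\mathfrak s)+w_++w_-\big)\pmod 2.\tag{4.1}$$

*Proof.* Pull all data back from $N$ and choose $f$ equivariant under $S^1\times\langle\sigma\rangle$. Subscripts $\pm$ on vector spaces denote eigenspaces of $\sigma$. Fix $0\neq h\in H^+_+$ in the given chamber.

**Step 1. Transversality.** The compact set $f^{-1}(h)$ lies in $\Omega=(V\setminus0)\times U$. The group acts freely on $\Omega$, except along
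$$\Omega_\pm=(V_\pm\setminus0)\times U_+,$$
where the isotropy group is generated by $(\pm1,\sigma)$. The restrictions
$$f_\pm:(V_\pm\oplus U_+)^+\to(V'_\pm\oplus U_+\oplus H^+_+)^+$$
are finite dimensional approximations for $(N,\bar{\mathfrak s})$ and $(N,\bar{\mathfrak s}+\kappa)$.

First perturb so that $h$ is a regular value of both. This leaves finitely many orbits in $\Omega_\pm$. At a point of such an orbit the normal derivative is a map
$$V_\mp\oplus U_-\to V'_\mp\oplus U_-\oplus H^+_-.$$
The two sides have the same real dimension, because
$$2\big(\dim_{\mathbb C}V_\mp-\dim_{\mathbb C}V'_\mp\big)=b^+(N)+1=\dim H^+_-.$$
The isotropy group acts on both sides by $-1$, so it imposes no condition on this map. A small equivariant perturbation therefore makes the normal derivative invertible along each orbit.

These orbits are now transversal and isolated. On the rest of $\Omega$ the action is free, so a further perturbation makes $h$ a regular value of $f$.

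**Step 2. Counting.** The set $f^{-1}(h)$ consists of $m$ pairs of circles exchanged by $\sigma$, and of $n_\pm$ circles in $\Omega_\pm$. Each circle in $\Omega_\pm$ has a sign $\epsilon$ as a solution for $f_\pm$, and a sign $\nu$ given by its normal determinant. With compatible orientations, its sign as a solution for $f$ is $\epsilon\nu$. Up to sign,
$$w_\pm=\sum_{\Omega_\pm}\epsilon,\qquad SW(X,\mathfrak s)=\sum_{\Omega_+\cup\Omega_-}\epsilon\nu+\sum_{\text{pairs}}(\pm2).$$
This proves the first assertion.

Now let $w_\pm$ be even. Then $n_+$ and $n_-$ are even. If $n'$ is the number of circles with $\nu=-1$, the right side of (4.1) is $m+n'$ modulo 2.

**Step 3. The Arf invariant.** The mapping torus of $f$ is an approximation for $X_\sigma$. Thus $\mathcal M_\sigma$ is the mapping torus of $\sigma$ on $f^{-1}(h)$, a union of $m+n_++n_-$ tori. On each torus the $S^1$-orbit has $q=1$, by Lemma 3.3. Its Arf invariant is therefore $q(b)$ for any embedded curve $b$ which meets an orbit transversally once.

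By the dimension counts in Step 1, there is an isomorphism of real $\langle\sigma\rangle$-representations
$$\Theta:V\oplus U\to W\oplus\mathbb R.$$
Frame the family by $\Theta$ and by the translation invariant framing of the base.

For an exchanged pair, let $b$ be traced by a point $x$ as it runs twice round the base. Over the double cover of the base the flat bundles are trivial, and both $\Theta$ and the map $A_x$ of (3.1) are constant. Hence $b$ has the translation invariant framing, and $q(b)=1$.

For a circle in $\Omega_+$, let $b$ be traced by one of its points $x$ as it runs once round the base. Here $A_x$ commutes with $\sigma$, and its restriction to the $(-1)$-eigenspace is the normal derivative. The framing of $b$ differs from the translation invariant one by the bundle automorphism induced by $\Theta^{-1}A_x$. By Lemma A.2,
$$q(b)=c_++\begin{cases}0,&\nu=1,\\ 1,&\nu=-1,\end{cases}$$
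where $c_+$ is the same for all circles in $\Omega_+$.

For the circles in $\Omega_-$, replace the lift of $\sigma$ to the spinors by its negative. Multiplication by $e^{i\pi t}$ identifies the two mapping tori, and the two framings differ by a fixed loop in $O$. So the same formula holds with some constant $c_-$.

Adding up gives $\beta_{\mathfrak s}(\sigma)=m+n'+c_+n_++c_-n_-=m+n'$. ∎

## 5. Exotic diffeomorphisms

Let $Y$ be a closed simply connected symplectic 4-manifold. Let $T\subset Y$ be a symplectic torus of square zero with $\pi_1(Y\setminus T)=1$, and let $S=Y\#_TY$ be the double along $T$. If $T$ is a regular fibre of the rational elliptic surface $Y=E(1)$, then $S$ is the K3 surface.

**Main Theorem I.** *For every $r\ge1$ there is a smooth manifold $X$ homeomorphic to $S$ such that $\mathcal T(X)$ surjects onto $(\mathbb Z/2)^r$. In particular, there are homotopy K3 surfaces with exotic diffeomorphisms.*

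We begin with a model for $S$. Let $Z$ be the complement of a standard symplectic neighbourhood of $T$. Put
$$A=\{a\in\mathbb C/\mathbb Z:|\mathrm{Im}\,a|\le1\},\qquad \iota(x,y,a)=(x+\tfrac12,\,y,\,-a)\quad\text{on }T^2\times A.$$
Then
$$S=Z\cup(T^2\times A)\cup Z,$$
where the second copy of $Z$ is attached so that $\iota$ extends by exchanging the two copies. The manifold $S$ is simply connected and $\iota$ is free.

The symplectic sum form [10] can be taken to be a product form on $T^2\times A$ and to agree on the two copies of $Z$. Hence $N=S/\iota$ is symplectic.

Let $F$ be the class of $T^2\times\{a\}$. The fixed points $0$ and $\frac12$ of $a\mapsto-a$ give two symplectic tori $T_0,T_1\subset N$ of square zero. Both classes pull back to $F$. So if $u=[T_0]$, then $[T_1]=u+e\kappa$ with $e\in\{0,1\}$. For any other $a$, the torus $T^2\times\{a\}$ embeds in $N$ with class $2u$.

**Definition 5.1.** For small $\varepsilon>0$ and $a$ in the interior of $A$, put
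$$e_a(x,y,z)=(x,\,y,\,a+\varepsilon e^{2\pi ix}z),\qquad z\in D^2.$$
Fix knots $J_1,\dots,J_r$. For a configuration $\mathbf a=(a_1,a_1',\dots,a_r,a_r')$ of distinct points, let $X_{\mathbf a}$ be obtained from $S$ by surgery with $J_l$ along both $e_{a_l}$ and $e_{a_l'}$, for every $l$.

The factor $e^{2\pi ix}$ is chosen so that
$$\iota\,e_a(x,y,z)=e_{-a}(x+\tfrac12,y,z)\tag{5.1}$$
for *every* $a$, including the fixed points.

Suppose that each pair $\{a_l,a'_l\}$ is invariant under $a\mapsto-a$. By (5.1), $\iota$ then extends to a free involution $\sigma_{\mathbf a}$ of $X_{\mathbf a}$. It sends $(x,p)$ in the piece $\mathbb R/\mathbb Z\times M_{J_l}$ at $a$ to $(x+\frac12,p)$ in the piece at $-a$.

Let $\mathbf a^0$ be a configuration with $a'_l=-a_l$ for all $l$. For $1\le i\le r$, let $\mathbf a^i$ be obtained from it by replacing the $i$-th pair with $(0,\frac12)$. Put $X=X_{\mathbf a^0}$.

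**Lemma 5.2.** *The manifold $X$ is homeomorphic to $S$. It carries free involutions $\sigma_0,\dots,\sigma_r$, where $(X,\sigma_i)$ is equivariantly diffeomorphic to $(X_{\mathbf a^i},\sigma_{\mathbf a^i})$. Each of them acts on $H^2(X)\cong H^2(S)$ as $\iota$ does.*

*Proof.* The $y$-circles slide into the simply connected piece $Z$, so $X$ is simply connected by Lemma 2.3. It has the intersection form of $S$, and so it is homeomorphic to $S$ by Freedman's theorem [8].

Join $\mathbf a^0$ to $\mathbf a^i$ by a path of configurations. For small $\varepsilon$ there is an isotopy of $A$, fixed near the boundary, which carries the $\varepsilon$-discs along this path by translations. Its end $\varphi$ gives a diffeomorphism $\tilde\varphi=\mathrm{id}\times\varphi$ of $S$, isotopic to the identity, with $\tilde\varphi\, e_a=e_{\varphi(a)}$ at the points of $\mathbf a^0$.

Thus $\tilde\varphi$ induces a diffeomorphism $\Phi_i:X\to X_{\mathbf a^i}$. For the collapse maps $c_i:X_{\mathbf a^i}\to S$ we have
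$$c_i\Phi_i=\tilde\varphi\,c_0\simeq c_0,\qquad c_i\sigma_{\mathbf a^i}=\iota\,c_i.$$
Take $\sigma_i=\Phi_i^{-1}\sigma_{\mathbf a^i}\Phi_i$. ∎

In particular $\sigma_0\sigma_i\in\mathcal T(X)$.

Let $\bar{\mathfrak s}_0$ be the canonical spin$^c$ structure of $N$. By the adjunction formula, all the structures $\bar{\mathfrak s}_0+ju+\delta\kappa$, with $j\in\mathbb Z$ and $\delta\in\{0,1\}$, have $d=0$. In multiplicative notation, with $\kappa^2=1$, put
$$P=\sum_{j,\delta}SW(N,\bar{\mathfrak s}_0+ju+\delta\kappa)\,u^j\kappa^\delta,$$
using the symplectic chamber if $b^+(N)=1$. Proposition 2.5 gives
$$P=\pm1+(\text{terms with }j>0).\tag{5.2}$$

Each $X/\sigma_i$ is obtained from $N$ by knot surgeries, so it has a corresponding series $P_i$. Write $\Delta_l=\Delta_{J_l}$.

**Lemma 5.3.** *Up to sign,*
$$P_0=P\prod_l\Delta_l(u^2),\qquad P_i=P\,\Delta_i(u)\,\Delta_i(u\kappa^e)\prod_{l\ne i}\Delta_l(u^2)\quad(i\ge1).$$

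*Proof.* An exchanged pair of surgeries descends to one knot surgery on a torus of class $2u$. At a fixed point of $a\mapsto -a$, the inserted piece descends to $(\mathbb R/\frac12\mathbb Z)\times M_{J_i}$. This is a knot surgery with $J_i$ on $T_0$ or $T_1$. Apply Proposition 2.4. ∎

Let $\mathfrak s_j$ be the spin$^c$ structure on $X$ with $c_1(\mathfrak s_j)=c_1(S)+2jF$. By Lemma 5.2, it is the pull-back of $\bar{\mathfrak s}_0+ju$ from each of the quotients $X/\sigma_i$.

*Proof of Main Theorem I.* Every symmetric integral Laurent polynomial with value 1 at 1 is an Alexander polynomial. Choose $J_l$ with
$$\Delta_l(t)=2t^l-3+2t^{-l}.$$
For example, $J_1$ can be the knot $5_2$.

Since $\Delta_l\equiv1\pmod2$, all the $P_i$ are congruent to $P$ modulo 2. By (5.2), their coefficients with $j<0$ are even. So for $j<0$, Proposition 4.1 shows that $SW(X,\mathfrak s_j)$ is even and that (4.1) applies to every $\sigma_i$.

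Add the formulas for $\sigma_0$ and $\sigma_i$. The term $SW(X,\mathfrak s_j)$ cancels, and we obtain
$$\beta_{\mathfrak s_j}(\sigma_0\sigma_i)\equiv\tfrac12\,[u^j]\,(P_0-P_i)\big|_{\kappa=1}\pmod 2,$$
where $[u^j]$ denotes the coefficient of $u^j$. Modulo 4 we have
$$\Delta_i(u)^2\equiv1,\qquad \Delta_i(u^2)\equiv1+2(u^{2i}+u^{-2i}).$$
Therefore
$$\beta_{\mathfrak s_j}(\sigma_0\sigma_i)\equiv[u^j]\,(u^{2i}+u^{-2i})\,P\big|_{\kappa=1}\pmod 2.$$
By (5.2), this equals 1 for $j=-2i$ and 0 for $j<-2i$. Hence the matrix $\big(\beta_{\mathfrak s_{-2l}}(\sigma_0\sigma_i)\big)_{1\le l,i\le r}$ is triangular with ones on the diagonal. It follows that
$$(\beta_{\mathfrak s_{-2}},\dots,\beta_{\mathfrak s_{-2r}}):\mathcal T(X)\to(\mathbb Z/2)^r$$
is onto. ∎

The knots just used are not fibred. For K3 we can also obtain a symplectic example.

**Proposition 5.4.** *Let $S=K3$, $r=1$, and let $J_1$ be the $(3,4)$ torus knot. Then $X$ is a symplectic homotopy K3 surface, and $\sigma_0\sigma_1$ is exotic.*

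*Proof.* Surgery with a fibred knot on a symplectic torus is a symplectic sum [7], [10], so $X$ is symplectic.

Here $b^+(N)=1$, and $c_1(N)$ is torsion. Crossing the wall changes $w_+$ and $w_-$ by the same number $\pm1$. Thus $w_+-w_-$ is independent of the chamber, for $N$ and for both quotients of $X$. For $N$, these differences are the coefficients of $P|_{\kappa=-1}$. This series has no negative powers by (5.2), and no positive powers by charge conjugation. So $P|_{\kappa=-1}=\pm1$.

We have $\Delta_1=t^3-t^2+1-t^{-2}+t^{-3}$, and $SW(X,\mathfrak s_2)=\pm[t^2]\Delta_1^2=\pm2$. By Proposition 4.1, for each quotient the numbers $w_+$ and $w_-$ have equal parity. They are therefore both even in one of the two chambers. In that chamber (4.1) applies, and we may replace $w_++w_-$ by $w_+-w_-$. Lemma 5.3 now gives
$$\beta_{\mathfrak s_2}(\sigma_0\sigma_1)\equiv\tfrac12[u^2]\Big(\Delta_1(u^2)-\Delta_1(u)\Delta_1\big((-1)^eu\big)\Big)=\tfrac12(0+2)=1.\qquad∎$$

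**Remark 5.5.** If $S$ is minimal, then $X$ is irreducible. Suppose otherwise. Since $X$ has nonzero Seiberg–Witten invariants, it has a negative definite summand with $b_2>0$. By [13], every basic class $L$ then has a basic companion $L+2E$ with $E^2=-1$.

By Proposition 2.4, the basic classes of $X$ and $S$ agree modulo $F$, and $F$ is orthogonal to all of them. Take $L$ congruent to $c_1(S)$ modulo $F$. We obtain a class $a$ on $S$ with $a^2=-1$ and $SW(S,\mathfrak s_0+a)\ne0$. By [26], $S$ contains a symplectic $(-1)$-sphere, a contradiction.

For a non-spin example, take $Y=E(3)$, and let $T$ be the torus of a Gompf–Mrowka nucleus [11] disjoint from a section. It can be made symplectic [10]. Then $S$ contains a sphere of square $-3$, and $S$ is minimal by [29].

## 6. The boundary Dehn twist

Let $D\subset X$ be a ball, and let $\mathrm{Diff}(X,D)$ be the group of diffeomorphisms fixing $D$ pointwise. Its group of components is the mapping class group of $X\setminus\mathrm{int}\,D$ relative to the boundary.

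The boundary Dehn twist $\tau$ rotates the spheres of a collar of $\partial D$ by the generator of $\pi_1SO(4)$. It is central and satisfies $\tau^2=1$. For simply connected $X$ it generates the kernel of the surjection $\pi_0\mathrm{Diff}(X,D)\to\pi_0\mathrm{Diff}^+(X)$.

**Main Theorem II.** *There are infinitely many pairwise non-diffeomorphic symplectic homotopy K3 surfaces $X$ which admit a homomorphism*
$$\hat\beta:\pi_0\mathrm{Diff}(X,D)\to\mathbb Z/2\qquad\text{with}\quad\hat\beta(\tau)=1.$$
*Consequently $\tau$ is nontrivial in the abelianization, and*
$$\pi_0\mathrm{Diff}(X,D)\cong\mathbb Z/2\times\pi_0\mathrm{Diff}^+(X).$$

We use the model of Section 5 with $Y=E(1)$, written as
$$K3=Z\cup(T^3\times[-1,1])\cup Z.$$
Since $H^3(Z,\partial Z)=H_1(Z)=0$, every class in $H^2(T^3)$ extends over both copies of $Z$. Hence $H_2(T^3;\mathbb R)$ injects into $H_2(K3;\mathbb R)$. Its image $I$ is isotropic of dimension $3=b^+$.

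Choose a basis $C_1,C_2,C_3$ of $H_2(T^3;\mathbb Z)$ on which $dx\wedge dy$ is positive, and put $C_4=C_1+C_2+C_3$. Represent these four classes by linear tori at different heights, with linear framings. The tori are disjoint and symplectic.

Fix integers $0<g_1<g_2<g_3<g_4$. Let $X$ be obtained by surgery on $C_a$ with the $(2,2g_a+1)$ torus knot, for $a=1,\dots,4$.

Apply Lemma 2.3 to the part of the manifold below a given height, adding one torus at a time. This shows that $X$ is simply connected. So $X$ is a homotopy K3 surface, and it is symplectic because the knots are fibred.

Let $\mathfrak s$ be its spin structure. By Proposition 2.4, up to sign,
$$\sum_{v\in H^2(X;\mathbb Z)} SW(X,\mathfrak s+v)\,t^v=\prod_{a=1}^4\Delta_a(t^{C_a}),\tag{6.1}$$
where $\Delta_a$ is the Alexander polynomial of the $a$-th knot. The right side is symmetric and its coefficients sum to 1. Hence $SW(X,\mathfrak s)$ is odd.

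**Lemma 6.1.** *Every orientation preserving diffeomorphism of $X$ acts on $I$ as the identity.*

*Proof.* The convex hull of the support of (6.1) is the Minkowski sum of the segments $[-v_a,v_a]$, where $v_a=g_aC_a$. No two of these are parallel, so the edges of the polytope are translates of the four segments. A diffeomorphism preserves the polytope, and therefore permutes the $v_a$ up to sign.

Up to scale, the only linear relation among them is
$$\frac{v_1}{g_1}+\frac{v_2}{g_2}+\frac{v_3}{g_3}-\frac{v_4}{g_4}=0.$$
Its coefficients have distinct absolute values. So the permutation is trivial and the four signs agree. Thus the diffeomorphism acts on $I$ by $\pm1$.

An isotropic subspace meets a negative definite one trivially. Hence the orthogonal projection $I\to H^+$ is an isomorphism for every metric. Acting by $-1$ on $I$ would therefore reverse the orientation of $H^+$. This would force $SW(X,\mathfrak s)=-SW(X,\mathfrak s)$, which is impossible. ∎

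*Proof of Main Theorem II.* Consider a bundle with structure group $\mathrm{Diff}(X,D)$ over a compact oriented $B$ of dimension at most 2. It has a unique fibrewise spin structure extending the product one on $B\times D$. We frame the family as follows.

- By Lemma 6.1, $I$ is a constant subbundle of the cohomology bundle. Its projection trivializes $H^+$.
- The quaternionic bundles $V,V'$ are trivial, since the groups $Sp(n)$ are connected and simply connected. Over a circle their quaternionic trivializations are unique up to homotopy.
- If $B$ is a circle, we give it the bounding framing.

For $g\in\pi_0\mathrm{Diff}(X,D)$, let $\hat\beta(g)$ be the Arf invariant of $\mathcal M_g$ with this framing.

The standard framing of a planar pair of pants restricts to the bounding framing on each boundary circle. The other two trivializations also exist over the pair of pants, and they restrict to the ones just specified. So the cobordism in the proof of Proposition 3.4 shows that $\hat\beta$ is a homomorphism.

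It remains to evaluate $\hat\beta(\tau)$, which we do as in [14]. As a diffeomorphism of $X$, the twist is isotopic to the identity by an isotopy which rotates $D$ through a full turn. Thus its mapping torus is $X\times S^1$, with the spin structure whose monodromy on spinors is $-1$.

The path $e^{i\pi t}\in S^1$ identifies the corresponding family of maps $f$ with the product family. For the product framing, with the bounding framing on the base, $\mathcal M$ bounds.

Our quaternionic trivialization uses instead a path from $1$ to $-1$ in $Sp(n)$. On each quaternionic line, the two trivializations differ by the loop
$$v\mapsto e^{-i\pi t}\,v\,e^{i\pi t},\qquad 0\le t\le1.$$
This loop rotates one real plane through a full turn, so it generates $\pi_1(O)$. Since $\dim_{\mathbb H}V-\dim_{\mathbb H}V'=k/2=1$, the two framings of the family differ by the generator. Lemmas A.1 and 3.3 give
$$\hat\beta(\tau)=SW(X,\mathfrak s)=1\pmod 2.$$

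As $\tau$ is central, the product decomposition follows.

Finally, an edge of the polytope of (6.1) parallel to $C_4$ contains $2g_4+1$ points of the support. The number of basic classes is therefore unbounded as $g_4\to\infty$, and we obtain infinitely many diffeomorphism types. ∎

## Appendix A. Two lemmas on framings

**Lemma A.1.** *Let $\Sigma$ be a closed framed surface and $p:\Sigma\to S^1$ a smooth map. Twisting the framing by the pull-back of the generator of $\pi_1(O)$ changes the Arf invariant by the class in $\pi_1^s$ of a regular fibre of $p$.*

*Proof.* Let $\phi\in H_1(\Sigma;\mathbb Z/2)$ be the class of a regular fibre. The new quadratic form is $q'(c)=q(c)+c\cdot\phi=q(c+\phi)+q(\phi)$. The Arf invariant is the value which a quadratic form takes most often, so $\mathrm{Arf}(q')=\mathrm{Arf}(q)+q(\phi)$. The components of the fibre are disjoint, so $q(\phi)$ is the number of nonbounding components modulo 2. ∎

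**Lemma A.2.** *Let $E=E_+\oplus E_-$ be a real representation of $\mathbb Z/2$, and let $R$ be an equivariant automorphism of $E$. The induced automorphism of the associated flat bundle over $S^1$ defines a nontrivial class in $\pi_1(O)$ if and only if $\det(R|_{E_-})<0$.*

*Proof.* Deform $R$ through equivariant automorphisms to a diagonal matrix with entries $\pm1$. The class is additive over the lines. A trivial line contributes a constant loop.

For the entry $-1$ on a Möbius line, add a second Möbius line with the identity map. Their sum is a trivial plane bundle, in which the first line turns through the angle $\pi t$, $0\le t\le1$. The resulting loop of reflections is a fixed reflection composed with rotation by $2\pi t$. This is the generator of $\pi_1(O)$. ∎
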